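\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\spa}{\operatorname{sp}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{The optimal degree of two-dimensional local spectral expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A connected two-dimensional simplicial complex is a $\lambda$-local spectral expander if the random walk on every vertex link has second eigenvalue at most $\lambda$. For large graphs, the Alon--Boppana theorem says that a second eigenvalue $\lambda$ requires degree of order $\lambda^{-2}$. The corresponding order for two-dimensional complexes was not known. Ramanujan complexes have degree of order $\lambda^{-4}$, while the available lower bound, under regularity assumptions, was of order $\lambda^{-3}$.

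We prove that Ramanujan complexes are optimal up to a constant factor. Every large $\lambda$-local spectral expander that is tripartite or two-sided has a vertex with $\Omega(\lambda^{-4})$ neighbors and a vertex contained in $\Omega(\lambda^{-6})$ triangles. No regularity or symmetry is assumed. The same argument gives a counterpart to \.Zuk's criterion for property (T): a group with $n$ generators whose link has second eigenvalue at most $cn^{-1/4}$ is finite, and the exponent $1/4$ is sharp.
\end{abstract}

\section{Introduction}

The link of a vertex $z$ in a two-dimensional simplicial complex $X$ is the graph formed by the edges opposite to $z$ in the triangles of $X$. We call $X$ a \emph{$\lambda$-local spectral expander} if it is connected and the random walk on every link has second largest eigenvalue at most $\lambda$ (see Section~\ref{subsec:lse} for the exact definition). Two versions are in common use. In the \emph{tripartite} version, every triangle has one vertex of each of three colors. In the \emph{two-sided} version, the eigenvalues of the links are also at least $-\lambda$. Such complexes and their higher-dimensional analogues underlie agreement tests and short probabilistically checkable proofs \cite{DK,BMVY,DOV}. There one wants $\lambda$ to be small, and one pays for the degree.

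It is therefore natural to fix $\lambda$ and ask how small the degree of an infinite family can be. For graphs the answer is of order $\lambda^{-2}$, the lower bound being the Alon--Boppana theorem \cite{Nilli}. In dimension two, the Ramanujan complexes of \cite{LSV,Li} achieve $O(\lambda^{-4})$ neighbors and $O(\lambda^{-6})$ triangles per vertex. The Alon--Boppana type theorem of \cite{Li} compares these complexes with other quotients of the same building. It does not exclude a better trade-off for complexes with a different local structure.

Lower bounds of the latter kind have been proved under regularity assumptions. Chapman, Linial and Peled \cite{CLP} studied graphs with regular links, and Dikstein and Hopkins \cite{DH} proved degree lower bounds for classes of regular complexes in all dimensions. In dimension two, the results of \cite{CLP} lead to $\Omega(\lambda^{-3})$ neighbors and $\Omega(\lambda^{-5})$ triangles, as we recall below. We are not aware of an earlier bound with larger exponents. Our main result closes the gap. Logarithms are natural throughout.

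\begin{theorem}[See Theorem~\ref{thm:weighted} for a weighted version]\label{thm:main}
Let $0<\lambda\le 2^{-11}$, and let $X$ be a finite two-dimensional $\lambda$-local spectral expander that is tripartite or two-sided. If $X$ has more than $\exp(52\log^2(1/\lambda))$ vertices, then
\begin{enumerate}
\item some vertex of $X$ has at least $2^{-18}\lambda^{-4}$ neighbors;
\item some vertex of $X$ lies in at least $2^{-22}\lambda^{-6}$ triangles.
\end{enumerate}
\end{theorem}

The proof has two parts, which can be read separately:
\begin{itemize}
\item A local part, showing that a sparse expander graph has many vertices and edges.
\item A global part, showing that a large local spectral expander has a sparse link.
\end{itemize}
The second part is the main one.

\subsection{Sparsity of links}

We attach to a weighted bipartite graph a number $\spa\ge1$, its \emph{sparsity} (Definition~\ref{def:sparsity}). For an unweighted biregular graph, it is the reciprocal of the edge density.

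\begin{theorem}[See Corollary~\ref{cor:sparse} for a quantitative formulation]\label{thm:introsparse}
Let $0<\lambda\le 2^{-11}$ and $D\ge 1$. Every sufficiently large finite tripartite $\lambda$-local spectral expander in which each vertex has at most $D$ neighbors has a link of sparsity greater than $2^{-16}\lambda^{-2}$.
\end{theorem}

The following comparison shows where the exponent $2$ comes from.
\begin{itemize}
\item Applying the Alon--Boppana theorem to the $1$-skeleton ignores the triangles and gives only $\Omega(\lambda^{-2})$ neighbors.
\item By \cite{CLP}, a large $a$-regular graph with $b$-regular links has second adjacency eigenvalue at least $b+2\sqrt{a-b-1}-o(1)$. The term $b$ reflects the poor expansion of a ball of radius one when links are dense. Together with the trickling down theorem \cite{Opp}, this gives $a/b=\Omega(\lambda^{-1})$. Proposition~\ref{prop:size} then yields $\Omega(\lambda^{-3})$ neighbors and $\Omega(\lambda^{-5})$ triangles.
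\item We look at distance of order $\log(1/\lambda)$ instead. Along a random strip of triangles, the effect of dense links accumulates from one vertex to the next. It eventually contradicts the expansion of the $1$-skeleton as soon as the sparsity is a small multiple of $\lambda^{-2}$.
\end{itemize}

Here is an informal outline of the last point. Let $z_0,z_1,\dots$ be a random sequence in which any three consecutive vertices form a triangle. Given $z_0$ and $z_t$, let $B_t$ and $F_t$ measure how concentrated the backward neighbor $z_{t-1}$ and the forward neighbor $z_{t+1}$ are in the link of $z_t$. If all links have sparsity at most $K$, then in an averaged sense
\[
F_t\lesssim 1+\lambda^2B_t,\qquad B_{t+2}\lesssim KF_t,\qquad F_tB_{t+1}\gtrsim\lambda^{-2}.
\]
If $\lambda^2K$ is small, the first two estimates drive $F_t$ towards $1$. Then $B_t\lesssim K$, which is incompatible with the third estimate.

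These strips are close to the geodesic flows on Ramanujan complexes studied in \cite{LLP}. Our use of a telescoping sum of information quantities follows the entropy method for random walks \cite{KV}. The idea of forcing finiteness by showing that a vertex has more and more neighbors pointing back to the origin appears, in combinatorial form, in work of Mulder \cite{Mulder} and Weetman \cite{Weetman}.

\subsection{A spectral criterion for finiteness}

Let $\Gamma$ be a group generated by a finite non-empty subset $S$. Let $R\subseteq S^3$ be a set of triples $(s_0,s_1,s_2)$ with $s_0s_1s_2=1$. We assume that $R$ is closed under cyclic rotation and that every element of $S$ occurs in some triple. The \emph{link} $L(R)$ is the bipartite graph on two copies of $S$ with an edge $(s_0,s_1)$ for each $(s_0,s_1,s_2)\in R$.

If $S=S^{-1}$, $1\notin S$ and $R$ consists of all triples with product $1$, then $L(R)$ is the bipartite double cover of the graph in \.Zuk's criterion \cite{Zuk}. That criterion gives property (T) when the second eigenvalue is less than $1/2$. We show that a much smaller eigenvalue gives finiteness.

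\begin{theorem}\label{thm:groups}
If the random walk on $L(R)$ has second largest eigenvalue at most $\lambda=2^{-11}|S|^{-1/4}$, then $\Gamma$ is finite, of order at most $\exp(52\log^2(1/\lambda))$.
\end{theorem}

For comparison, a random triangular presentation of density $\delta$ has a link of degree about $|S|^{3\delta-1}$. The inverse square root of this degree crosses $|S|^{-1/4}$ at $\delta=1/2$, the density at which these groups collapse \cite{Zuk}. Corollary~\ref{cor:graphs} is a version of Theorem~\ref{thm:groups} for graphs with regular links and no group action.

\subsection{Complexes of type $\widetilde A_2$}\label{subsec:A2}

We recall the examples showing that the exponents above are sharp. Let $q$ be a prime power. The Bruhat--Tits building of $\operatorname{PGL}_3(\mathbb F_q((t)))$ has arbitrarily large finite tripartite quotients in which every link is the incidence graph of the projective plane over $\mathbb F_q$, see \cite{LSV}. The random walk on this graph has second eigenvalue $\sqrt q/(q+1)<q^{-1/2}$. The number of neighbors of a vertex, the number of triangles containing it and the sparsity of its link are, respectively,
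\[
2(q^2+q+1),\qquad (q+1)(q^2+q+1),\qquad \frac{q^2+q+1}{q+1}.
\]
Taking $q$ to be a power of $2$ between $\lambda^{-2}$ and $2\lambda^{-2}$, we obtain the following from Theorem~\ref{thm:main}.

\begin{corollary}
As $\lambda\to0$, the least possible maximal degree of an infinite family of finite tripartite $\lambda$-local spectral expanders is $\Theta(\lambda^{-4})$ if one counts neighbors, and $\Theta(\lambda^{-6})$ if one counts triangles.
\end{corollary}

Likewise, for every prime power $q$ there is an infinite group with $|S|=q^2+q+1$ for which $L(R)$ is the incidence graph of a projective plane of order $q$ \cite{CMSZ}. So the exponent $1/4$ in Theorem~\ref{thm:groups} cannot be lowered.

\begin{remark}
We have not optimized the constants. In the two-sided case we prove the lower bound but do not give a matching construction. Our argument does not cover one-sided expanders that are not tripartite, and it does not determine the optimal exponents in dimension three or more.
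\end{remark}

\subsection{Organization}

Section~\ref{sec:prelim} fixes the notation, reduces two-sided expanders to tripartite ones and recalls the trickling down theorem. Section~\ref{sec:bipartite} contains the estimates concerning a single link. In Section~\ref{sec:galleries} we study random galleries and prove Theorem~\ref{thm:introsparse}. Theorems~\ref{thm:main} and~\ref{thm:groups} are deduced in Section~\ref{sec:degree}.

\section{Preliminaries}\label{sec:prelim}

The material in this section is standard. We allow infinite complexes because they are needed for the finiteness results.

\subsection{Weighted simplicial complexes}

By a \emph{complex} we mean a locally finite pure two-dimensional simplicial complex $X$ together with a weight function $w$ from its triangles to $(0,\infty)$. We write $X(0)$, $X(1)$ and $X(2)$ for the sets of vertices, edges and triangles, and abbreviate $\{x,y\}$ and $\{x,y,z\}$ to $xy$ and $xyz$. The complex is \emph{unweighted} if every triangle has weight $1$. The statements in the introduction refer to this case.

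The weight of a vertex or an edge is the total weight of the triangles containing it, and
\[
w(X)=\sum_{\tau\in X(2)}w(\tau)\in(0,\infty].
\]
We denote by $D(X)$ the supremum of the number of neighbors of a vertex, and by $N(X)$ the supremum of the number of triangles containing a vertex. Then $D(X)\le 2N(X)$ and $N(X)\le D(X)^2$.

The complex is \emph{tripartite} if $X(0)=V_0\sqcup V_1\sqcup V_2$ and each triangle meets each $V_i$. Indices are read modulo $3$. In this case
\begin{equation}\label{eq:marginal}
\sum_{y\in V_j,\ xy\in X(1)}w(xy)=w(x)\qquad\text{for }x\in V_i,\ j\ne i.
\end{equation}

\subsection{Local spectral expansion}\label{subsec:lse}

The \emph{link} of a vertex $z$ is the graph on the neighbors of $z$ with an edge $xy$ of weight $w(xyz)$ for each triangle $xyz$. Its random walk moves from $x$ to $y$ with probability $w(xyz)/w(xz)$. Eigenvalues are always counted with multiplicity.

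\begin{definition}
Let $0<\lambda<1$. A complex $X$ is a \emph{$\lambda$-local spectral expander} if it is connected and the random walk on each link has second largest eigenvalue at most $\lambda$. It is \emph{two-sided} if, in addition, all eigenvalues of these walks are at least $-\lambda$.
\end{definition}

One often requires the same bound for the $1$-skeleton. By the proof of Lemma~\ref{lem:trickle}, for $\lambda<1/2$ adding this upper bound changes $\lambda$ by a factor of at most $2$.

We identify a finite weighted bipartite graph without isolated vertices with a probability distribution $\pi$ on a product $A\times A'$ whose marginals $\pi(x)$ and $\pi(y)$ are positive. The non-zero eigenvalues of its random walk are plus and minus the non-zero singular values of the matrix $\big(\pi(x,y)/\sqrt{\pi(x)\pi(y)}\big)$. Hence the second largest eigenvalue is at most $\lambda$ if and only if
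\begin{equation}\label{eq:mixing}
\E_\pi[\varphi(x)\psi(y)]\le \E_\pi\varphi\cdot\E_\pi\psi+\lambda\sqrt{\Var_\pi\varphi\cdot\Var_\pi\psi}
\end{equation}
for all $\varphi:A\to\R$ and $\psi:A'\to\R$. We then call $\pi$ \emph{$\lambda$-expanding}.

In a tripartite complex the link of $z$ is bipartite. It corresponds to the distribution
\[
\pi_z(x,y)=\frac{w(xyz)}{w(z)},\qquad\text{with marginals}\qquad \pi_z(x)=\frac{w(xz)}{w(z)},\quad \pi_z(y)=\frac{w(yz)}{w(z)}.
\]

\subsection{From two-sided to tripartite expanders}

Given a complex $X$, let $\widetilde X$ be the tripartite complex on $X(0)\times\Z/3\Z$ with a triangle $\{(x,0),(y,1),(z,2)\}$ of weight $w(xyz)$ for each ordered triangle $(x,y,z)$ of $X$.

\begin{observation}\label{obs:cover}
If $X$ is a two-sided $\lambda$-local spectral expander, then $\widetilde X$ is a tripartite $\lambda$-local spectral expander. Moreover,
\[
D(\widetilde X)=2D(X),\qquad N(\widetilde X)=2N(X),\qquad w((z,i))=2w(z),\qquad w(\widetilde X)=6w(X).
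\]
\end{observation}

\begin{proof}
The link of $(z,i)$ is the bipartite double cover of the link of $z$. Its eigenvalues are those of the link of $z$ and their negatives, so the second largest is at most $\lambda$. If $xz\in X(1)$, then $(x,i)$ is adjacent to $(z,j)$ whenever $i\ne j$. Thus any two vertices above $z$ have a common neighbor, and $\widetilde X$ is connected because $X$ is. The formulas follow from the definition.
\end{proof}

\subsection{Trickling down}

We need the following form of the trickling down theorem \cite{Opp}, whose proof goes back to Garland's method \cite{Garland,Zuk}. We include the usual argument in order to cover infinite complexes. For a finite set $T$ of vertices, write $w(T)=\sum_{v\in T}w(v)$.

\begin{lemma}\label{lem:trickle}
Let $X$ be a tripartite $\lambda$-local spectral expander with $\lambda<1/2$. If $h:X(0)\to\R$ is supported on a finite set $T$, then
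\[
\sum_{xy\in X(1)}w(xy)h(x)h(y)\le\left(\frac{\lambda}{1-\lambda}+\frac{w(T)}{3w(X)}\right)\sum_{v\in X(0)}w(v)h(v)^2 .
\]
The second fraction is read as $0$ if $w(X)=\infty$.
\end{lemma}

\begin{proof}
On $\ell^2(X(0),w)$, consider the self-adjoint contraction
\[
Mh(z)=\frac1{2w(z)}\sum_{x:\,xz\in X(1)}w(xz)h(x).
\]
The left hand side in the lemma equals $\langle h,Mh\rangle$, and it also equals $\sum_z w(z)\E_{\pi_z}[h(x)h(y)]$.

Fix $z$, and let $m_1,m_2$ be the means of $h$ on the two sides of its link. Then $Mh(z)=(m_1+m_2)/2$, and so $m_1m_2\le Mh(z)^2\le(m_1^2+m_2^2)/2$. By \eqref{eq:mixing} and the inequality of arithmetic and geometric means,
\[
\E_{\pi_z}[h(x)h(y)]\le m_1m_2+\lambda\Big(M(h^2)(z)-\frac{m_1^2+m_2^2}2\Big)\le\lambda M(h^2)(z)+(1-\lambda)Mh(z)^2 .
\]
Multiplying by $w(z)$ and summing gives $\langle h,Mh\rangle\le\lambda\|h\|^2+(1-\lambda)\|Mh\|^2$. By density this holds for all $h\in\ell^2(X(0),w)$. Hence the polynomial $(1-\mu)(\lambda-(1-\lambda)\mu)$ is non-negative on the spectrum of $M$, and the spectrum lies in $[-1,\lambda/(1-\lambda)]\cup\{1\}$.

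Since $X$ is connected, the fixed vectors of $M$ are the constants if $w(X)<\infty$, and only $0$ otherwise. In the first case, the projection of $h$ to the constants has squared norm
\[
\frac{\big(\sum_v w(v)h(v)\big)^2}{3w(X)}\le\frac{w(T)}{3w(X)}\|h\|^2 .
\]
The lemma now follows from the spectral theorem.
\end{proof}

\section{Bipartite expanders}\label{sec:bipartite}

Throughout this section, $\pi$ is a $\lambda$-expanding distribution on $A\times A'$, and expectations are taken over $(x,y)\sim\pi$. We first bound the sparsity of $\pi$ in terms of its size. We then prove the estimate that will control one step of the walk in a link.

\subsection{Sparsity and size}

\begin{definition}\label{def:sparsity}
We set
\[
\rho(x,y)=\frac{\pi(x,y)}{\pi(x)\pi(y)},\qquad \spa(\pi)=\big(\E\,\rho(x,y)^{1/3}\big)^3,
\]
and call $\spa(\pi)$ the \emph{sparsity} of $\pi$. For the link of a vertex $z$ in a tripartite complex we write
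\[
\rho_z(x,y)=\frac{w(xyz)\,w(z)}{w(xz)\,w(yz)}.
\]
\end{definition}

The exponent $1/3$ is chosen so that the second part of the next proposition holds for all weights.

\begin{proposition}\label{prop:size}
\begin{enumerate}
\item We have $\spa(\pi)\le1+\lambda^2|A|$.
\item If $\pi$ is supported on at most $N$ pairs, then $\spa(\pi)\le16(1+\lambda^4N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $x_0\in A$, and put $\varphi=\mathbf 1_{x_0}/\pi(x_0)$ and $\psi=\rho(x_0,\cdot)$. Both functions have mean $1$, we have $\Var\varphi\le1/\pi(x_0)$, and
\[
\E[\varphi(x)\psi(y)]=\E[\rho(x,y)\mid x=x_0]=\E\psi^2=1+\Var\psi .
\]
So \eqref{eq:mixing} gives $\Var\psi\le\lambda^2/\pi(x_0)$, that is,
\begin{equation}\label{eq:row}
\E[\rho(x,y)\mid x=x_0]\le1+\frac{\lambda^2}{\pi(x_0)}.
\end{equation}
Averaging over $x_0$ gives $\E\rho\le1+\lambda^2|A|$, and (i) follows from Jensen's inequality.

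For (ii), consider the random variables
\[
\alpha=\frac{\rho(x,y)}{1+\lambda^2/\pi(x)},\qquad \beta=\frac{\rho(x,y)}{1+\lambda^2/\pi(y)},\qquad\gamma=\frac1{N\pi(x,y)}.
\]
Each has mean at most $1$. For $\alpha$ and $\beta$ this is \eqref{eq:row} and its analogue for $A'$. If $\pi(x)\ge\lambda^2$ then $\rho\le2\alpha$, and if $\pi(y)\ge\lambda^2$ then $\rho\le2\beta$. In the remaining case,
\[
\rho^2\le\frac{4\lambda^4\alpha\beta}{\pi(x)\pi(y)}=4\lambda^4N\,\alpha\beta\gamma\,\rho .
\]
Thus in all cases $\rho^{1/3}\le(2\alpha+2\beta)^{1/3}+(4\lambda^4N)^{1/3}(\alpha\beta\gamma)^{1/3}$. The inequalities of Jensen and H\"older give
\[
\E\rho^{1/3}\le4^{1/3}\big(1+(\lambda^4N)^{1/3}\big).
\]
It remains to take cubes and use $(1+u)^3\le4(1+u^3)$ for $u\ge0$.
\end{proof}

\subsection{Spreading of densities}

One step of the walk should turn a density of height $f$ into one of height at most about $1+\lambda^2f$. The following form of this statement loses no constant, and it applies to densities that take values on many scales.

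\begin{lemma}\label{lem:spread}
If $f:A\to[0,\infty)$ and $g:A'\to[0,\infty)$ satisfy $\E f=\E g=1$, then
\[
\E\left[f(x)\sqrt{\frac{g(y)}{1+\lambda^2f(x)}}\,\right]\le1 .
\]
\end{lemma}

\begin{proof}
Put $\varphi=f/\sqrt{1+\lambda^2f}$ and $\psi=\sqrt g$. By \eqref{eq:mixing} and the Cauchy--Schwarz inequality in $\R^2$,
\[
\E[\varphi(x)\psi(y)]\le\sqrt{(\E\varphi)^2+\lambda^2\Var\varphi}\ \sqrt{(\E\psi)^2+\Var\psi}.
\]
The last factor is $\sqrt{\E g}=1$. Using Cauchy--Schwarz once more,
\[
(\E\varphi)^2+\lambda^2\Var\varphi\le\E f\cdot\E\frac f{1+\lambda^2f}+\E\frac{\lambda^2f^2}{1+\lambda^2f}=\E f=1 .\qedhere
\]
\end{proof}

\section{Random galleries}\label{sec:galleries}

In this section, $X$ is a tripartite $\lambda$-local spectral expander with $D=D(X)<\infty$. We define the random gallery, prove precise forms of the three estimates from the introduction, and combine them.

\subsection{Definition and first properties}

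\begin{definition}
Let $z_0$ be a random vertex of $V_0$ taking finitely many values. The \emph{random gallery} starting at $z_0$ is the sequence of vertices $z_t\in V_t$, $t\ge0$, defined by
\[
\PP(z_1=y\mid z_0)=\frac{w(z_0y)}{w(z_0)},\qquad \PP(z_{t+2}=z\mid z_0,\dots,z_{t+1})=\frac{w(z_tz_{t+1}z)}{w(z_tz_{t+1})}.
\]
For a vertex $x\in V_t$ and an edge $xy$ with $y\in V_{t+1}$, we define the densities
\[
p_t(x)=\frac{\PP(z_t=x\mid z_0)}{w(x)},\qquad e_t(x,y)=\frac{\PP(z_t=x,\ z_{t+1}=y\mid z_0)}{w(xy)}.
\]
These depend on $z_0$. Finally, for $t\ge0$ we define the random variables
\[
F_t=\frac{e_t(z_t,z_{t+1})}{p_t(z_t)},\qquad B_{t+1}=\frac{e_t(z_t,z_{t+1})}{p_{t+1}(z_{t+1})},\qquad \rho_t=\rho_{z_{t+2}}(z_t,z_{t+1}).
\]
\end{definition}

Each of these random variables is positive and takes finitely many values, so all expectations below are finite sums.

\begin{lemma}\label{lem:basic}
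\begin{enumerate}
\item We have $F_0=1$ and $F_1=\rho_{z_1}(z_0,z_2)$.
\item For every $t\ge0$, we have $\E[1/F_t]\le1$ and $\E\log F_t\ge0$.
\item Given $z_0$, the vertex $z_t$ takes at most $D^{\lceil t/2\rceil}$ values.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $z_0$ and $z_t=x$, the probability that $z_{t+1}=y$ is
\begin{equation}\label{eq:forward}
\frac{e_t(x,y)}{p_t(x)}\,\pi_x(y).
\end{equation}
For $t=0$ this probability is $\pi_x(y)$, and for $t=1$ it is $w(z_0xy)/w(z_0x)=\rho_x(z_0,y)\pi_x(y)$. This proves (i). By \eqref{eq:forward}, the conditional expectation of $1/F_t$ is a sum of $\pi_x(y)$ over some of the $y\in V_{t+1}$, so it is at most $1$. The rest of (ii) is Jensen's inequality. Part (iii) holds because $z_1$ is adjacent to $z_0$ and $z_{t+2}$ is adjacent to $z_t$.
\end{proof}

\subsection{Three estimates}

The first estimate comes from the expansion of the links.

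\begin{lemma}\label{lem:one}
For every $t\ge1$,
\[
\E\sqrt{\frac{F_t}{1+\lambda^2B_t}}\le1 .
\]
\end{lemma}

\begin{proof}
Condition on $z_0$ and on $z_t=z$. On the two sides of the link of $z$, define
\[
f(x)=\frac{e_{t-1}(x,z)}{p_t(z)},\qquad g(y)=\frac{e_t(z,y)}{p_t(z)}.
\]
The conditional laws of $z_{t-1}$ and $z_{t+1}$ are $f(x)\pi_z(x)$ and $g(y)\pi_z(y)$, so $f$ and $g$ have mean $1$ under $\pi_z$. The conditional law of the pair $(z_{t-1},z_{t+1})$ is
\[
f(x)\pi_z(x)\frac{w(xyz)}{w(xz)}=f(x)\pi_z(x,y).
\]
Since $B_t=f(z_{t-1})$ and $F_t=g(z_{t+1})$, the claim is Lemma~\ref{lem:spread} for $\pi_z$.
\end{proof}

The second estimate passes from the link of $z_t$ to the link of $z_{t+2}$. It does not use expansion.

\begin{lemma}\label{lem:two}
For every $t\ge0$,
\[
\E\,\frac{B_{t+2}}{\rho_tF_t}\le1 .
\]
\end{lemma}

\begin{proof}
Condition on $z_0$. For each possible value $z$ of $z_{t+2}$, let $Q_z(y)$ be the probability that $z_{t+1}=y$ given $z_{t+2}=z$. The event $(z_t,z_{t+1},z_{t+2})=(x,y,z)$ has probability $e_t(x,y)w(xyz)$. On this event $B_{t+2}=Q_z(y)w(z)/w(yz)$, and therefore
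\[
\frac{B_{t+2}}{\rho_tF_t}=\frac{Q_z(y)w(z)}{w(yz)}\cdot\frac{w(xz)w(yz)}{w(xyz)w(z)}\cdot\frac{p_t(x)}{e_t(x,y)}=\frac{p_t(x)\,w(xz)\,Q_z(y)}{e_t(x,y)\,w(xyz)}.
\]
So the expectation is the sum of $p_t(x)w(xz)Q_z(y)$ over the triples of positive probability. Sum first over $y$, and then over $z$ using \eqref{eq:marginal}. The result is at most $\sum_xp_t(x)w(x)=1$.
\end{proof}

The third estimate comes from the expansion of the $1$-skeleton. It is the only one that needs $X$ to be large.

\begin{lemma}\label{lem:three}
Let $\lambda\le1/4$ and let $k\ge1$ be an integer. Assume that $w(v)\le\lambda D^{-k}w(X)$ for every vertex $v$, which is automatic if $w(X)=\infty$. Then, for $0\le t\le2k-1$,
\[
\E\,(F_tB_{t+1})^{-1/2}\le4\lambda .
\]
\end{lemma}

\begin{proof}
Condition on $z_0$. Let $h$ be equal to $\sqrt{p_t}$ on $V_t$, to $\sqrt{p_{t+1}}$ on $V_{t+1}$ and to $0$ on $V_{t+2}$. Then $\sum_vw(v)h(v)^2=2$. By Lemma~\ref{lem:basic}(iii), the support $T$ of $h$ has at most $2D^k$ elements, so $w(T)/w(X)\le2\lambda$.

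The event $(z_t,z_{t+1})=(x,y)$ has probability $e_t(x,y)w(xy)$, and on it $(F_tB_{t+1})^{-1/2}=h(x)h(y)/e_t(x,y)$. By Lemma~\ref{lem:trickle}, the expectation is at most
\[
\sum_{xy\in X(1)}w(xy)h(x)h(y)\le2\Big(\frac{4\lambda}3+\frac{2\lambda}3\Big)=4\lambda .\qedhere
\]
\end{proof}

\subsection{Dense links force a small complex}

We state the main step in terms of the corners that the gallery visits. This lets us apply it to both finite and infinite complexes.

\begin{theorem}\label{thm:key}
Let $0<\lambda\le2^{-11}$, $K=2^{-16}\lambda^{-2}$ and $k=\lceil8\log(1/\lambda)\rceil$. Assume that some random gallery in $X$ satisfies
\begin{equation}\label{eq:hyp}
\E\,\rho_{z_1}(z_0,z_2)^{1/3}\le K^{1/3}\qquad\text{and}\qquad\E\,\rho_t^{1/3}\le K^{1/3}\quad\text{for all }t\ge0 .
\end{equation}
Then $w(X)<\infty$, and some vertex $v$ satisfies $w(v)>\lambda D^{-k}w(X)$.
\end{theorem}

\begin{proof}
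Assume that the conclusion fails, so that Lemma~\ref{lem:three} applies. For $t\ge0$, set
\[
U_t=F_t^{-1/4},\qquad Y_t=\Big(\frac{\lambda^2B_{t+2}}{F_t}\Big)^{1/4}.
\]

\emph{Step 1: $Y_t$ is small.} By H\"older's inequality, Lemma~\ref{lem:two} and \eqref{eq:hyp},
\begin{equation}\label{eq:Y}
\E Y_t\le\lambda^{1/2}\Big(\E\frac{B_{t+2}}{\rho_tF_t}\Big)^{1/4}\big(\E\rho_t^{1/3}\big)^{3/4}\le(\lambda^2K)^{1/4}=\frac1{16}.
\end{equation}

\emph{Step 2: two consecutive $U_t$ have mean close to $1$.} Lemma~\ref{lem:one} and Jensen's inequality give $\E\log F_{t+2}\le\E\log(1+\lambda^2B_{t+2})$. Also,
\[
\frac{1+\lambda^2B_{t+2}}{F_t}=U_t^4+Y_t^4\le(U_t+Y_t)^4 .
\]
Using $\log u\le u-1$ and \eqref{eq:Y}, we obtain
\[
\E\log F_{t+2}-\E\log F_t\le4\,\E\log(U_t+Y_t)\le\frac14-4(1-\E U_t).
\]
We sum this over $t=0,\dots,2k-1$. By Lemma~\ref{lem:basic}, $\E\log F_{2k}$ and $\E\log F_{2k+1}$ are non-negative and $\log F_0=0$. By the same lemma, \eqref{eq:hyp} and Jensen's inequality,
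\[
\E\log F_1\le\log K\le2\log(1/\lambda)\le k/4 .
\]
So the left hand sides add up to at least $-k/4$, and
\[
\sum_{t=0}^{2k-1}(1-\E U_t)\le\frac14\Big(\frac k2+\frac k4\Big)=\frac{3k}{16}.
\]
Grouping the terms into $k$ consecutive pairs, we find $t\le2k-2$ such that
\begin{equation}\label{eq:pair}
(1-\E U_t)+(1-\E U_{t+1})\le\frac3{16}.
\end{equation}
We fix this $t$ for the rest of the proof.

\emph{Step 3: a lower bound for $\E\sqrt{U_tU_{t+1}}$.} For $u\ge0$,
\[
u^4-4u+3=(1-u)^2(u^2+2u+3)\ge3(1-u)^2 .
\]
Since $\E U_j^4\le1$ by Lemma~\ref{lem:basic}(ii), it follows that $3\,\E(1-U_j)^2\le4(1-\E U_j)$ for every $j$. By \eqref{eq:pair}, the random variable $Z=(1-U_t)^2+(1-U_{t+1})^2$ has mean at most $1/4$. As $\sqrt{U_tU_{t+1}}\ge\min(U_t,U_{t+1})\ge1-\sqrt Z$, we get
\begin{equation}\label{eq:lower}
\E\sqrt{U_tU_{t+1}}\ge\frac12 .
\end{equation}

\emph{Step 4: an upper bound for the same quantity.} By the definitions of $U$ and $Y$,
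\[
\Big(\frac{U_tU_{t+1}}{Y_t}\Big)^2=\frac1\lambda\,(F_{t+1}B_{t+2})^{-1/2}.
\]
Since $t+1\le2k-1$, Lemma~\ref{lem:three} shows that this has mean at most $4$. Hence $\E[U_tU_{t+1}/Y_t]\le2$. The Cauchy--Schwarz inequality and \eqref{eq:Y} now give
\[
\big(\E\sqrt{U_tU_{t+1}}\big)^2\le\E\Big[\frac{U_tU_{t+1}}{Y_t}\Big]\cdot\E Y_t\le\frac18 ,
\]
which contradicts \eqref{eq:lower}.
\end{proof}

\begin{corollary}\label{cor:sparse}
Let $0<\lambda\le2^{-11}$ and $k=\lceil8\log(1/\lambda)\rceil$. If $X$ is finite and $w(v)\le\lambda D^{-k}w(X)$ for every vertex $v$, then some vertex $z$ satisfies $\spa(\pi_z)>2^{-16}\lambda^{-2}$. For finite unweighted $X$, the assumption holds whenever $|X(0)|\ge3D^{k+2}/\lambda$.
\end{corollary}

\begin{proof}
Choose $z_0\in V_0$ with probability $w(z_0)/w(X)$. By induction on $t$, the edge $z_tz_{t+1}$ has law $w/w(X)$ on the edges between $V_t$ and $V_{t+1}$, and the triangle $z_tz_{t+1}z_{t+2}$ has law $w/w(X)$ on $X(2)$. Conditioned on its vertex of a given color being $z$, the opposite edge of this triangle has law $\pi_z$. So if $\spa(\pi_z)\le2^{-16}\lambda^{-2}$ for all $z$, then \eqref{eq:hyp} holds, and Theorem~\ref{thm:key} contradicts the assumption on the weights.

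For the last statement, note that an unweighted complex has $w(v)\le D^2$ and $w(X)\ge|X(0)|/3$.
\end{proof}

\section{Degree bounds and finiteness}\label{sec:degree}

We now combine the results of the two previous sections. We begin with finite complexes, and then turn to groups and graphs.

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{theorem}\label{thm:weighted}
Let $0<\lambda\le2^{-11}$ and $\ell=\log(1/\lambda)$. Let $X$ be a finite weighted $\lambda$-local spectral expander that is tripartite or two-sided. If $w(v)\le e^{-50\ell^2}w(X)$ for every vertex $v$, then
\[
D(X)\ge2^{-18}\lambda^{-4}\qquad\text{and}\qquad N(X)\ge2^{-22}\lambda^{-6}.
\]
\end{theorem}

\begin{proof}
By Observation~\ref{obs:cover}, it suffices to show that $D(X)\ge2^{-17}\lambda^{-4}$ and $N(X)\ge2^{-21}\lambda^{-6}$ when $X$ is tripartite. Assume that one of these inequalities fails. If it is the first, Proposition~\ref{prop:size}(i) gives, for every vertex $z$,
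\[
\lambda^2\spa(\pi_z)\le\lambda^2+\lambda^4D(X)\le2^{-22}+2^{-17}\le2^{-16}.
\]
If it is the second, Proposition~\ref{prop:size}(ii) gives
\[
\lambda^2\spa(\pi_z)\le16\lambda^2+16\lambda^6N(X)\le2^{-18}+2^{-17}\le2^{-16}.
\]
In both cases $D(X)\le\lambda^{-6}$. With $k=\lceil8\ell\rceil$, and since $\ell\ge7$,
\[
\lambda D(X)^{-k}\ge e^{-\ell-6\ell(8\ell+1)}\ge e^{-50\ell^2}.
\]
Hence Corollary~\ref{cor:sparse} applies, and it gives a vertex $z$ with $\lambda^2\spa(\pi_z)>2^{-16}$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell=\log(1/\lambda)\ge7$. If one of the two conclusions fails, then $D(X)\le\lambda^{-6}$. Every vertex $v$ then satisfies
\[
\frac{w(v)}{w(X)}\le\frac{3D(X)^2}{|X(0)|}\le e^{13\ell-52\ell^2}\le e^{-50\ell^2},
\]
and Theorem~\ref{thm:weighted} gives a contradiction.
\end{proof}

\begin{remark}
For general weights it is not enough to assume that $X$ has many vertices. Consider a strip of triangles $v_tv_{t+1}v_{t+2}$ with weights $\theta^t$, where $0<\theta<1$. Its links are paths with at most three edges. For a path with three edges the second singular value is $\sqrt\theta/(1+\theta)$, and the shorter paths are complete bipartite graphs. So the strip is a $\sqrt\theta$-local spectral expander with $D(X)\le4$, however long it is.
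\end{remark}

\subsection{Proof of Theorem~\ref{thm:groups}}

\begin{proof}
Consider the unweighted tripartite complex on $\Gamma\times\Z/3\Z$ with triangles
\[
\{(g,i),\ (gs_0,i+1),\ (gs_0s_1,i+2)\},\qquad g\in\Gamma,\quad i\in\Z/3\Z,\quad (s_0,s_1,s_2)\in R .
\]
Since $R$ is closed under rotation, the triangles containing a given vertex $(g,i)$ correspond bijectively to the triples in $R$ through this formula. The neighbors of $(g,i)$ are the vertices $(gs_0^{-1},i-1)$ and $(gs_1,i+1)$ with $s_0,s_1\in S$. Two of them form a triangle with $(g,i)$ exactly when $(s_0,s_1)$ is an edge of $L(R)$. So every link is isomorphic to $L(R)$.

Let $X$ be the connected component of $(1,0)$. It is a tripartite $\lambda$-local spectral expander with $D(X)=2|S|$. As $S$ generates $\Gamma$, the set $X(0)$ projects onto $\Gamma$.

Start the random gallery at $z_0=(1,0)$, and label the triangle $z_tz_{t+1}z_{t+2}$ by the triple that corresponds to it at the vertex $z_t$. We claim that this label is uniformly distributed on $R$. For $t=0$ this follows from the definition of the gallery. Assume it holds for $t$. Then the second entry $s_1$ of the label is distributed as the first entry of a uniform triple, because $R$ is closed under rotation. Given $s_1$, the next label is uniform among the triples beginning with $s_1$. This proves the claim.

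Using invariance under rotation again, each of the three corners of $z_tz_{t+1}z_{t+2}$ is a uniform edge of $L(R)$. By Proposition~\ref{prop:size}(i), the sparsity of $L(R)$ is at most
\[
1+\lambda^2|S|\le(2^{-22}+2^{-44})\lambda^{-2}\le2^{-16}\lambda^{-2}.
\]
Thus \eqref{eq:hyp} holds. By Theorem~\ref{thm:key}, $X$ has finitely many triangles, so $\Gamma$ is finite. Finally, $D(X)<2^{-18}\lambda^{-4}$, so Theorem~\ref{thm:main} gives $|\Gamma|\le|X(0)|\le\exp(52\log^2(1/\lambda))$.
\end{proof}

\subsection{Graphs with regular links}

Following \cite{CLP}, we call a graph \emph{$(a,b)$-regular} if it is $a$-regular and the neighbors of each vertex induce a $b$-regular graph. For such graphs no group action is needed.

\begin{corollary}\label{cor:graphs}
Let $G$ be a connected, possibly infinite, $(a,b)$-regular graph with $b\ge1$, and let $\lambda=2^{-11}a^{-1/4}$. Assume that for each vertex, all adjacency eigenvalues of the graph induced on its neighbors, except the largest, lie in $[-\lambda b,\lambda b]$. Then $G$ is finite and has at most $\exp(52\log^2(1/\lambda))$ vertices.
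\end{corollary}

\begin{proof}
The triangles of $G$ form an unweighted two-sided $\lambda$-local spectral expander $X$ with the same vertices as $G$. In $\widetilde X$ we have $\rho_z(x,y)=a/b$ at every corner of every triangle. By Proposition~\ref{prop:size}(i), $a/b\le1+\lambda^2a\le2^{-16}\lambda^{-2}$. So every random gallery in $\widetilde X$ satisfies \eqref{eq:hyp}, and $\widetilde X$ is finite by Theorem~\ref{thm:key}. Since $D(X)=a<2^{-18}\lambda^{-4}$, the bound on the number of vertices follows from Theorem~\ref{thm:main}.
\end{proof}

In particular, suppose that there are arbitrarily large connected $(a,b)$-regular graphs in which all non-trivial eigenvalues of the neighborhoods have absolute value at most $2\sqrt b$. Then $a=\Omega(b^2)$.

\end{document}
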